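\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}\newcommand{\FF}{\mathcal F}\newcommand{\II}{\mathcal I}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\bx}{\mathbf x}\newcommand{\bL}{\mathbf L}\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathrm{res}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\head}[1]{\par\bigskip\noindent\textbf{#1}\par\medskip\noindent}

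\title[Special cycles at vertex level]{Special cycles on GSpin Rapoport--Zink spaces of vertex level and representation densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\head{Introduction.}
Let $p$ be an odd prime. In \cite{KR}, Kudla and Rapoport computed the intersection number of two special cycles on Drinfeld's formal upper half plane and expressed it through representation densities. At a prime of good reduction such a number is a multiple of the derivative of one density. On the Drinfeld space two undifferentiated densities must be added, and their coefficients were found by comparing explicit formulas. In terms of orthogonal groups, the Drinfeld space is the Rapoport--Zink space of a vertex lattice of rank $3$ and type $2$. Here we prove the corresponding formula in every rank and at every vertex level of bad reduction, with all coefficients in closed form.

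A lattice $\Lambda$ in a quadratic space over $\Q_p$ is a \emph{vertex lattice of type $t$} if $\Lambda\subset\Lambda^\vee\subset p^{-1}\Lambda$ and $\dim\Lambda^\vee/\Lambda=t$. Fix a quadratic space $V$ of dimension $m=n+1\ge3$ and a vertex lattice $L\subset V$ of type $h$, and put $a=m-h$. We assume $0<h<m$, since the types $0$ and $m$ give good reduction. Let $\M$ be the height zero part of the basic Rapoport--Zink space for $\mathrm{GSpin}(V)$ of level $L$. It is a formal scheme of total dimension $n$ over $W=W(\overline\F_p)$. Its special quasi-endomorphisms form a quadratic space $\V$ with the same dimension and discriminant as $V$ and the opposite Hasse invariant.

Every vertex lattice $\Lambda\subset\V$ of type $h$ defines a point $z_\Lambda$ of $\M$. On the Drinfeld space these are the superspecial points. Let $\N$ be the blow-up of $\M$ in the $z_\Lambda$, with exceptional divisors $E_\Lambda$. It is regular. For $x\in\V\setminus\{0\}$, let $Z(x)\subset\N$ be the locus where $x$ lifts to an endomorphism. We show that $Z(x)$ is a Cartier divisor, and we put
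$$Z^\res(x)=Z(x)-\sum_{\Lambda\ni x}E_\Lambda .$$
In the Drinfeld case $Z^\res(x)$ is the pull-back of the divisor $Z(x)^{\rm pure}$ of \cite{KR}.

Let $\alpha(L,T)$ be the representation density and $\alpha'(L,T)$ its derivative, normalized as in \cite{KR} (see \S4). Put
$$\nu(L)=p^{-a(a-1)/2}\,|SO(L/pL^\vee)|\,|SO(L^\vee/L)|,\qquad
c_g=(-1)^{h+g}\,\frac{2\,p^{-g(h-g-1)}}{p^g+1}.$$

\begin{stmt}{Theorem A}
Let $\bx=(x_1,\dots,x_n)\in\V^n$ have nonsingular matrix of inner products $T$, and let $N_t(\bx)$ be the number of vertex lattices of type $t$ in $\V$ which contain $x_1,\dots,x_n$. Then
$$\big(Z(x_1),\dots,Z(x_n)\big)=-\frac{\alpha'(L,T)}{\nu(L)}+\sum_{1\le g\le h/2}c_g\,N_{h-2g}(\bx).$$
The number $(Z^\res(x_1),\dots,Z^\res(x_n))$ is given by the same expression with the term $g=0$ included. Both numbers depend only on the $GL_n(\Z_p)$-class of $T$.
\end{stmt}

Each $N_t$ is itself a normalized density, see (4.2). For $h=2$ we have $c_0=1$ and $c_1=-2/(p+1)$ in every dimension. On the Drinfeld space, and in the notation of \cite{KR}, the second formula reads
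$$e_p(T)=-\frac{\alpha'_p(S',-T)}{p+1}-\frac{2p^2\,\alpha_p(S,-T)}{(p+1)(p^2-1)}+\frac{\alpha_p(S'',-T)}{2(p-1)} .$$
This is Theorem B of that paper. (The 1998 preprint prints a different middle coefficient. Its Theorem A and Proposition 7.1 give the one above.)

There is a second family of divisors $Y(x)$, which belongs to $L^\vee$ as $Z(x)$ belongs to $L$. We treat all mixed intersections. For $I\subset\{1,\dots,n\}$, let $e_I(\bx)$ be the intersection number of the $Z^\res(x_i)$, $i\notin I$, and the $Y(x_i)$, $i\in I$. Call a lattice $\Lambda$ \emph{$I$-adapted} to $\bx$ if $x_i\in\Lambda$ for $i\notin I$ and $x_i\in\Lambda^\vee$ for $i\in I$. Let $N_{t,I}(\bx)$ be the number of $I$-adapted vertex lattices of type $t$, and let $\alpha_I$ be the density defined by the same conditions.

\begin{stmt}{Theorem B}
For $\bx$ and $T$ as in Theorem A and for every $I$,
\begin{equation}
e_I(\bx)=-\frac{\alpha_I'(L,T)}{\nu(L)}+\sum_{0\le g\le h/2}(-p^g)^{|I|}\,c_g\,N_{h-2g,I}(\bx).\tag{0.1}
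\end{equation}
If $Z^\res$ is replaced by $Z$ throughout, the formula is unchanged when $|I|\ge a$, and the term $g=0$ is omitted when $|I|<a$.
\end{stmt}

Let us compare this with earlier work. For self-dual lattices the formula, without additional terms, is the theorem of Li and Zhang \cite{LZ}, which we use. He, Zhang and Zhu \cite{HZZ} proved a formula for weighted cycles at almost self-dual level. He and Zhu treated two lattices of rank $4$ and type $2$, which correspond to products of modular curves \cite{HZ1} and of Drinfeld spaces \cite{HZ2}. The formulation with total transforms on a blow-up is theirs, and the right side of Theorem A specializes to that of \cite[Theorem 1.2.1]{HZ2}. We know of no earlier formula of this kind for $m\ge5$ and $2\le h\le m-2$. For unitary groups, corrections indexed by vertex lattices appear in \cite{HLSY}, \cite{CHZ} and \cite{Luo}.

The proof computes neither side for general $T$. As in \cite{MP} and \cite{HZZ}, we embed $L$ in a self-dual lattice. A finite cover of the generic fibre of $\N$ then has a second integral model, on which the intersection numbers are known from \cite{LZ}. The special divisors of the two models differ by vertical divisors. Our main step shows, by the negativity lemma of birational geometry, that the Fourier transform in $x$ exchanges the differences for $Z$ and for $Y$. An uncertainty principle then reduces (0.1) to a few orthogonal tuples. Local modularity and the uncertainty principle come from \cite{LZ}. The idea of playing $Z$-cycles against $Y$-cycles comes from the unitary case \cite{ZZ}, \cite{CHZ}, \cite{Luo}. We do not treat $p=2$, base fields other than $\Q_p$, or levels given by longer lattice chains.

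Sections 1 and 2 describe $\N$ and the equations of the special cycles. Sections 3 and 4 verify (0.1) for the orthogonal tuples just mentioned. Section 5 constructs the second model, section 6 compares the two, and section 7 completes the proof.

\head{Notation}
We write $\F=\overline\F_p$, $q(x)=(x,x)$ and $J=\Spin(\V)(\Q_p)$. For a vertex lattice $\Lambda$, the spaces $\bar\Lambda_0=\Lambda/p\Lambda^\vee$ and $\bar\Lambda_1=\Lambda^\vee/\Lambda$ carry the nondegenerate forms $q$ and $pq$, and $\nu(\Lambda)$ is defined like $\nu(L)$. A tuple of vectors is \emph{regular} if its matrix of inner products is nonsingular. The Fourier transform $\hat f$ is taken with an additive character $\psi$ of conductor $\Z_p$ and the self-dual measure. On $\V$ we put $\FF f=-p^{h/2}\hat f$, so that
\begin{equation}
\FF\,1_\Lambda=-p^g\,1_{\Lambda^\vee}\quad\text{for $\Lambda$ of type $h-2g$.}\tag{0.2}
\end{equation}
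On $\V^n$, the operator $\FF_I$ applies $\FF$ to the variables indexed by $I$.

\head{\S1. The Rapoport--Zink space and its blow-up}
Write $L=L_0\perp L_1$ with $L_0$ self-dual and $L_1=pL_1^\vee$, and fix $\Pi\in L_1$ with $\ord q(\Pi)=1$. In the Clifford algebra $C(V)$, where $x^2=q(x)$, let $H^e$ be the $\Z_p$-algebra generated by $L_0$ and $p^{-1}L_1L_1$. Put $H^o=H^e\Pi$ and $H=H^e\oplus H^o$. Then $H$ is an order with
$$H\cap V=L,\qquad H\Pi^{-1}\cap V=L^\vee .$$
The parahoric group scheme $\mathcal G$ of $\mathrm{GSpin}(V)$ attached to $L$ acts on $H$ from the left. Over $\Z_p[\sqrt p]$ the lattice generated by $L_0$ and $p^{-1/2}L_1$ is self-dual, with Clifford algebra $H\oplus\sqrt p\,H\Pi^{-1}$. Hence the very good Hodge embedding obtained in \cite[\S6]{KPZ} by tame restriction of scalars is a sum of copies of $H$. Thus $\M$ carries a $p$-divisible group $X$ attached to $H$, with a right action of $H$, and $\V$ acts on $X$ modulo an ideal of definition by quasi-endomorphisms.

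We use the following facts from \cite{KP}, \cite{KPZ}, \cite{PR} and \cite{HZhou}.

\smallskip
(M1) $\M$ is normal, flat and locally formally of finite type over $W$, and $J$ acts on it. It uniformizes the basic locus in the Kisin--Pappas model of a GSpin Shimura variety. An inclusion of vertex lattices $L\subset L^\diamond=L\perp L'$ induces a morphism $\M\to\M^\diamond$. It is compatible with the tensors, and $X^\diamond$ pulls back to $X\otimes_HH^\diamond$.

(M2) The period map from the generic fibre $\M_\eta$ to the quadric of isotropic lines in $\V$ is \'etale. Its image carries a $\Q_p$-local system $\mathbf V_{\rm et}$ with fibres isometric to $V$, and $\M_\eta$ parametrizes the vertex lattices $\mathcal L\subset\mathbf V_{\rm et}$ of type $h$. On the preimage of the hyperplane section $x^\perp$, a vector $x\in\V$ defines a section of $\mathbf V_{\rm et}$. The locus where $x$ (resp.\ $x\Pi$) lifts to $X$ is the open and closed part where this section lies in $\mathcal L$ (resp.\ $\mathcal L^\vee$).

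(M3) (\cite[Theorem 1.1]{HZhou}) The points $z\in\M(\F)$ correspond to the vertex $W$-lattices $M_z\subset\V\otimes W$ of type $h$ for which $(M_z+\sigma M_z)/M_z$ has length at most $1$. At $z$, the element $x$ (resp.\ $x\Pi$) is an endomorphism if and only if $x\in M_z$ (resp.\ $x\in M_z^\vee$). The irreducible components of $\M_\red$ are projective, form finitely many $J$-orbits, have compact open stabilizers, and have dimension at most $n-\frac12\min(a,h)$.

(M4) The de Rham homology $\mathbf H$ of $X$ is the twist of $H$ by a $\mathcal G$-torsor. The Hodge filtration defines a smooth equivariant morphism from this torsor to the local model. The latter is the closure, in the Grassmannian of $H$, of the subspaces $\ell\,C(V)$ with $\ell\subset V$ an isotropic line. Its special fibre has a unique closed orbit, the point $H\Pi/pH$. The points of $\M$ over this orbit are the $z_\Lambda$, defined by $M_{z_\Lambda}=\Lambda\otimes W$.

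We write $\bL$ and $\bL^\vee$ for the twists of $L$ and $L^\vee$. Then $\bL$ and $\bL^\vee\Pi$ are direct summands of $\End(\mathbf H)$, and the fibre of $\bL$ at $z$ is $M_z/pM_z$.

(M5) (\cite[\S\S3.1, 3.2, 4.2]{KP}, \cite[\S5]{KPZ}) Let $R_z=\hat\OO_{\M,z}$. The Dieudonn\'e display $\mathcal P$ of $X$ over Zink's ring $\widehat W(R_z)$ carries Frobenius invariant tensors, which define a $\mathcal G$-torsor lifting that of (M4). Hence $\bL$ and $\bL^\vee\Pi$ lift to direct summands of $\End(\mathcal P)$ which are Frobenius stable after inverting $p$. Since the embedding is very good, the crystalline trivialization of $\mathbf H$ over $R_z/(\fm_z^2,p)$ preserves the tensors.

\smallskip
The following description is due to Pappas and Zachos \cite{PZ}. We need it in Clifford coordinates.

\begin{stmt}{Lemma 1.1}
The formal scheme $\N$ is regular, and $E_\Lambda\simeq\PP^{a-1}\times\PP^{h-1}$ has normal bundle $\OO(-1,-1)$. Over each complete local ring $R$ of $\N$ the torsor can be trivialized so that
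$$\Fil=(1+p^{-1}\zeta)H^o_R,\qquad \zeta=\e uv,\qquad \e^2q(u)q(v)=-p^2 ,$$
where $u\in L_{0,R}$ and $v\in L_{1,R}$ are primitive and $\e$ is an equation of $\sum E_\Lambda$.
\end{stmt}

\begin{proof}
Embed $L_0\otimes L_1$ in $C(V)$ by multiplication. Then $\zeta\mapsto p^{-1}\zeta$ is a split injection into the affine chart $\Hom(H^o,H^e)$ of the Grassmannian. If $u+v$ is isotropic and $q(v)\ne0$, then $(u+v)C(V)$ is the graph of $uv^{-1}=p^{-1}\zeta$, where $\zeta$ has rank one and $\zeta^2=p^2$. So the local model meets the chart in the flat hypersurface $q(u)\cdot p^{-1}q(v)=-p$ of the cone of tensors $\zeta=u\otimes v$. The origin is the closed orbit, so the translates of this chart cover the local model.

The blow-up of the origin is the hypersurface $\e^2q(u)\cdot p^{-1}q(v)=-p$ in the total space of $\OO(-1,-1)$ over $\PP(L_0)\times\PP(L_1)$. Each of $\e$, $q(u)$, $p^{-1}q(v)$ is locally a unit or a coordinate, so this hypersurface is regular. Now apply (M4).
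\end{proof}

The vectors
$$\ell=u-p^{-1}\e\,q(u)\,v\in\bL^\vee,\qquad \ell'=v+p^{-1}\e\,q(v)\,u\in\bL$$
are primitive, and both span the Hodge line after inverting $p$. In particular $\ell$ defines a morphism $\N\to\PP(\bL^\vee)$ over $\M$, which on $E_\Lambda$ is the projection to $\PP^{a-1}$.

For $\xi\in\End(H_R)$ let $\ob(\xi)$ be the induced map from $\Fil\simeq H_R^o$ to $H_R/\Fil\simeq H_R^e$.

\begin{stmt}{Lemma 1.2}
For $\xi\in L_R$, resp.\ $\xi\in L_R^\vee$, we have
$$\ob(\xi)=2\e\,(\xi,\ell)\,\kappa,\qquad\text{resp.}\qquad \ob(\xi\Pi)=-2\e\,(\xi,\ell')\,\kappa' .$$
Here $\kappa(\eta)=p^{-1}v\eta$ and $\kappa'(\eta)=p^{-1}u\eta\Pi$ are nonzero modulo the maximal ideal.
\end{stmt}

\begin{proof}
Write $\xi=\xi_0+\xi_1$. Then $\ob(\xi)$ is left multiplication by $p^{-1}[\xi_0,\zeta]+\xi_1-p^{-2}\zeta\xi_1\zeta$. The Clifford relations give $[\xi_0,\zeta]=2\e(\xi_0,u)v$ and $\zeta\xi_1\zeta=2\e^2q(u)(\xi_1,v)v+p^2\xi_1$, whence the first formula. Right multiplication by $\Pi$ preserves $\Fil$ and induces $\eta\mapsto-p^{-1}\zeta\eta\Pi$ on $H^e_R$. Since $\ell'=p^{-1}\e q(v)\ell$, the second formula follows. For the last assertion evaluate at $\eta=\Pi$.
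\end{proof}

\head{\S2. Equations of the special cycles}
For $x\in\V\setminus\{0\}$, let $Z(x)$ and $Y(x)$ be the closed formal subschemes of $\N$ where $x$, resp.\ $x\Pi$, lifts to an endomorphism of $X$. Then $Z(x)\subset Y(x)\subset Z(px)$. The next result takes the place of Genestier's equations in \cite[\S3]{KR}.

\begin{stmt}{Proposition 2.1}
(i) $Z(x)$ and $Y(x)$ are Cartier divisors. In the complete local ring at a point of $Z(x)$, resp.\ $Y(x)$, an equation is $\e(\xi,\ell)$, resp.\ $\e(\xi,\ell')$, where $\xi$ is a section of $\bL$, resp.\ $\bL^\vee$, lifting the de Rham realization $\bar x$ of $x$ at that point.

(ii) If $x\in\Lambda$, then $\OO(Z(x))|_{E_\Lambda}\simeq\OO(0,-1)$. If $x\in\Lambda^\vee$, then $\OO(Y(x))|_{E_\Lambda}\simeq\OO(-1,0)$.
\end{stmt}

\begin{proof}
We treat $Z(x)$. For $Y(x)$ replace $\bL,\ell,\kappa$ by $\bL^\vee\Pi,\ell',\kappa'$. Let $(R,\fm)$ be the complete local ring, $z$ the image of its closed point in $\M$, and $\II\subset\fm$ the ideal of $Z(x)$. By (M2), $\II\ne0$.

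Suppose first that $(\bar x,\ell)\ne0$. Since $\ob(\bar x)=0$, we have $\e\in\fm$. Then $(\fm_z^2,p)R=(\e^2)$. By Grothendieck--Messing theory, (M5) and Lemma 1.2, the obstruction to lifting $x$ modulo $\e^2$ is $2\e(\bar x,\ell)\kappa$. Hence $\II+(\e^2)=(\e)$, and $\II=(\e)$.

Now suppose that $(\bar x,\ell)=0$. Let $S'\to S$ be a surjection of artinian quotients of $R$, with kernel $\fa$ killed by $\fm$. Assume that $x$ lifts to $S$ and that it acts on the display by an element of $\bL\otimes\widehat W(S)$, where $\bL$ also denotes the lift in (M5). We claim that the value of $x$ on the thickening $\widehat W(S')\to S$ lies in $\bL\otimes\widehat W(S')$.

This value is obtained as follows \cite{Zink}. Give $\fa$ the trivial divided powers, so that the divided Frobenius $\sigma_1$ is defined on the kernel of $\widehat W(S')\to S$. Choose a normal decomposition of $\mathcal P$, with structure matrix $\Psi$. For a lift $\xi\in\End(\mathcal P_{S'})$ of $x$, written in blocks, put
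$$\Theta\begin{pmatrix}\xi_{11}&\xi_{12}\\ \xi_{21}&\xi_{22}\end{pmatrix}
=\Psi\begin{pmatrix}\sigma\xi_{11}&p\,\sigma\xi_{12}\\ \sigma_1\xi_{21}&\sigma\xi_{22}\end{pmatrix}\Psi^{-1},$$
where $\xi_{21}$ is the block lifting the obstruction. The sequence $\Theta^i(\xi)$ becomes constant, and its limit is the value in question. So it suffices to show that $\Theta(\xi)\in\bL\otimes\widehat W(S')$ whenever $\xi\in\bL\otimes\widehat W(S')$.

We pass to a ring without $p$-torsion. Let $\mathbf t$ be the universal section of $\bL$ over $A=R[t_1,\dots,t_m]$, with coordinates chosen so that $t_1=(\mathbf t,\ell)$. Let $A\to S'$ send $\mathbf t$ to the image of $\xi$ in $\bL\otimes S'$. Then $t_1$ maps into $\fm$, and $\lambda=\e t_1$ maps into $\fa$. Inside $A[1/p]$ put
$$B_2=\sum_{i\ge2}A\,\lambda^i/i!,\qquad B=A+B_2 .$$
An element of $A\cap B_2$ is divisible by $t_1^2$. It is also divisible by $\e$. Indeed, if $\e$ is not a unit, it is a prime element with $\ord_\e p=2$, and $i-2\ord_p(i!)\ge1$. Hence $A\cap B_2\subset t_1\lambda A$ maps to $\fm\fa=0$. So $A\to S'$ extends to a surjection $B\to S'$ which kills $B_2$ and respects the divided powers on $\lambda A+B_2$.

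Lift $\xi$ to an element of $\bL\otimes W(B)$ above $\mathbf t$. By Lemma 1.2, $\Theta$ is defined on this lift. As $W(B)$ has no $p$-torsion, $\Theta$ is here conjugation by Frobenius. By (M5) its value lies in the direct summand $\bL\otimes W(B)$. Mapping to $W(S')\supset\widehat W(S')$ proves the claim.

Apply the claim successively to the rings $R/(\II+\fm^N)$, and then to $R/(\fm\II+\fm^N)\to R/(\II+\fm^N)$. In the limit, the crystalline realization of $x$ over $R/\fm\II$ is a section of $\bL$. Let $\xi$ be a lift of it to $R$. By Lemma 1.2, $\II=(\e(\xi,\ell))+\fm\II$, and Nakayama's lemma gives (i).

The group $X$ is constant on $E_\Lambda$. The obstruction to lifting $x$ to the first neighbourhood of $Z(x)$ therefore restricts to a nowhere vanishing section of $\Hom(H^o,H^e)\otimes\OO(-Z(x))|_{E_\Lambda}$. In both cases above it lies, at each point, in the line spanned by $\kappa$. These lines form a subbundle isomorphic to $\OO(0,-1)$. This proves (ii).
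\end{proof}

Put $Y^\res(x)=Y(x)-\sum_{\Lambda^\vee\ni x}E_\Lambda$. Both $Z^\res(x)$ and $Y^\res(x)$ are effective.

\begin{stmt}{Corollary 2.2}
For $x\in\Lambda$, the divisor $Z^\res(x)$ has class $(1,0)$ on $E_\Lambda$, and it contains the point $([u],[v])$ if and only if $(\bar x,u)=0$. For $x\in\Lambda^\vee$, the divisor $Y^\res(x)$ has class $(0,1)$, and it contains that point if and only if $(\bar x,v)=0$. \qed
\end{stmt}

\head{\S3. Intersection calculus}
Let $\mathcal Y$ be a formal scheme locally formally of finite type over $W$. The $r$-dimensional cycle of a coherent sheaf on $\mathcal Y$ means the collection of its lengths at the $r$-dimensional primes of the complete local rings.

\begin{stmt}{Lemma 3.1}
Let $\mathcal E$ be a coherent sheaf with support of dimension at most $r$, and let $A_1,\dots,A_r$ be effective Cartier divisors whose intersection with this support is a proper scheme. Then $\chi(\mathcal E\otimes^{\mathbb L}\OO_{A_1}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\OO_{A_r})$ depends only on the $r$-dimensional cycle of $\mathcal E$, and does so additively.
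\end{stmt}

\begin{proof}
We may assume $\mathcal Y$ noetherian. Put $\mathcal E_0=\mathcal E$, and let $\mathcal E_i\subset\mathcal E_{i-1}$ consist of the sections killed by a power of the ideal of $A_i$. The cycle of $\mathcal E$ determines those of $\mathcal E_r$ and of the $\mathcal E_{i-1}/\mathcal E_i$. The sheaf $\mathcal E_r$ lives on a proper scheme, where the assertion is classical. On $\mathcal E_{i-1}/\mathcal E_i$ the equation of $A_i$ is not a zero divisor. Its derived tensor product with $\OO_{A_i}$ is thus a sheaf of dimension at most $r-1$, whose cycle is determined by that of $\mathcal E_{i-1}/\mathcal E_i$. We conclude by induction on $r$.
\end{proof}

For $\dim\mathcal Y=n$ and $\mathcal E=\OO_{\mathcal Y}$ we denote this number by $(A_1,\dots,A_n)$. By the lemma it is additive in each divisor and satisfies the projection formula. Suppose that $\bigcap(A_i+B_i)$ is a proper scheme and that $A_i-B_i=\sum_Fm_{i,F}F$, where the $F$ are projective components of $\mathcal Y_\red$ of dimension $n-1$. Exchanging one divisor at a time, we obtain the finite sum
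\begin{equation}
(A_1,\dots,A_n)-(B_1,\dots,B_n)=\sum_F\sum_i m_{i,F}\,\deg\big(A_1\cdots A_{i-1}B_{i+1}\cdots B_n|_F\big).\tag{3.1}
\end{equation}
For regular $\bx$ the intersection $\bigcap Y(x_i)$ is a proper scheme, by Lemma 5.1 below. So the numbers in Theorems A and B are defined.

\begin{stmt}{Proposition 3.2}
Theorems A and B follow from (0.1).
\end{stmt}

\begin{proof}
Let $l=|I|$ and $k=n-l$. By (3.1), replacing $Z^\res$ by $Z$ adds one contribution for each $I$-adapted $\Lambda$ of type $h$, namely
$$\sum_{i=0}^{k-1}\deg\big((0,-1)^i\,(1,0)^{k-1-i}\,(-1,0)^l\big)\qquad\text{on }\PP^{a-1}\times\PP^{h-1}.$$
This equals $(-1)^{h-1+l}$ if $k\ge h$, that is if $l<a$, and it vanishes otherwise. In (0.1) the coefficient of $N_{h,I}$ is $(-1)^{h+l}$. This gives Theorem B, and Theorem A is the case $I=\emptyset$.
\end{proof}

Given $I$, call $x_i$ \emph{minimal} if $\ord q(x_i)$ equals $0$ for $i\notin I$ and $-1$ for $i\in I$. Call $\bx$ \emph{$I$-minimal} if its entries are minimal and pairwise orthogonal. The line of a minimal vector splits off from every adapted vertex lattice, and a line contains exactly one vertex lattice. Hence an $I$-minimal tuple has exactly one $I$-adapted vertex lattice $\Lambda$, and $\Lambda\otimes W$ is its only $I$-adapted vertex $W$-lattice. The type $t$ of $\Lambda$ satisfies $t\equiv h\bmod2$ and $|I|\in\{t-1,t\}$.

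\begin{stmt}{Proposition 3.3}
For $I$-minimal $\bx$ we have $e_I(\bx)=1$ if $|I|=t=h$, and $e_I(\bx)=0$ otherwise.
\end{stmt}

\begin{proof}
By (M3) the intersection is empty unless $t=h$, and then its points lie on $E_\Lambda$. If $|I|=h-1$, the $x_i$ with $i\notin I$ give a basis of $\bar\Lambda_0$, and the intersection is empty by Corollary 2.2. If $|I|=h$, the $Y^\res(x_i)$, $i\in I$, have no common point on $E_\Lambda$ for the same reason. Then (3.1) gives
$$e_I(\bx)=\sum_{j=0}^{h-1}\deg\big((1,0)^{a-1}(-1,0)^j(0,1)^{h-1-j}\big)=1.\qedhere$$
\end{proof}

\head{\S4. Representation densities}
Let $L^{[r]}$ be the orthogonal sum of $L$ and $r$ self-dual hyperbolic planes, and give it volume $1$. For nonsingular $T\in\mathrm{Sym}_n(\Q_p)$, the limit
$$\lim_{N\to\infty}p^{Nn(n+1)/2}\vol\{\mathbf y:\ L^{[r]}\text{ is $I$-adapted to }\mathbf y,\ (y_i,y_j)\equiv T_{ij}\bmod p^N\}$$
is the value at $\tau=p^{-r}$ of a polynomial $\alpha_I(L,T;\tau)$, cf.\ \cite[Appendix]{Ku}. We write $\alpha_I(L,T)$ and $\alpha'_I(L,T)$ for its value and its derivative at $\tau=1$, and we omit $I$ when it is empty.

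Let $T$ be the matrix of an $I$-minimal tuple, and put $l=|I|$, $k=n-l$. The two blocks of $T$ define nondegenerate spaces $\bar T_0$ and $\bar T_1$ over $\F_p$, of dimensions $k$ and $l$. Write $i(\cdot,\cdot)$ for the number of isometric embeddings. Hensel's lemma gives
\begin{equation}
\alpha_I(L,T;\tau)=\beta_k(\tau)\,i(\bar T_1,\bar L_1),\qquad
\beta_k(p^{-r})=p^{k(k+1)/2-(a+2r)k}\,i(\bar T_0,\bar L_0^{[r]}).\tag{4.1}
\end{equation}
Embedding the basis vectors of $\bar T_0$ one at a time writes $\beta_k$ as a product. The factor is $1-\epsilon p^{-j}$ when the remaining space has dimension $2j$ and sign $\epsilon$, where the split space has sign $+1$. It is $1+\epsilon p^{-j}$ when the remaining space has dimension $2j+1$ and the complement of the vector has sign $\epsilon$. The product $\beta_{a-1}$ of the first $a-1$ factors satisfies $\beta_{a-1}(1)\,|O(\bar L_1)|=2\nu(L)$.

We also recall the local form of Siegel's formula. Let $\Lambda$ be a vertex lattice of type $t\le n$ in any quadratic space of dimension $n+1$, and let $\bx$ be a regular $n$-tuple in that space, with matrix $T$. Then
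\begin{equation}
\alpha_I(\Lambda,T)=\delta\,\nu(\Lambda)\,N_{t,I}(\bx),\qquad\delta=1\text{ if }t=0,\quad\delta=2\text{ if }t>0.\tag{4.2}
\end{equation}
Indeed, the tuples with matrix $T$ form a torsor under the special orthogonal group. The Haar measure induced by the form $d\mathbf y/dT$ is independent of $T$, because this form is invariant under $GL_n$. So the left side is $\vol(SO(\Lambda))N_{t,I}(\bx)$, and the volume is found from (4.1) with $l=t$.

\begin{stmt}{Proposition 4.1}
Formula (0.1) holds for $I$-minimal tuples.
\end{stmt}

\begin{proof}
Let $\Lambda$ and $t$ be as in \S3. If $t>h$, then $l>h$ and all terms vanish. Let $t=h-2g$ with $g\ge0$. The sum in (0.1) is then $(-p^g)^lc_g$. In the Witt group, $V$ and $\V$ differ by the anisotropic space of dimension $4$. Hence $\bar L_i$ and $\bar\Lambda_i$ differ by the anisotropic plane, for $i=0,1$.

Let $g=0$. If $l=h$, then $\bar T_1=\bar\Lambda_1\not\simeq\bar L_1$, so $\alpha'_I=0$ and the right side of (0.1) is $1$. If $l=h-1$, then $\beta_k=\beta_{a-1}\cdot(1-\tau)$ and $i(\bar T_1,\bar L_1)=\frac12|O(\bar L_1)|$. So $-\alpha_I'/\nu(L)=1$, and the right side is $1-1=0$.

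Let $g\ge1$ and $l=t$, so that $k=a-1+2g$. Then
$$\beta_k=\beta_{a-1}\prod_{i=0}^{g-1}(1-p^{2i}\tau^2),\qquad i(\bar T_1,\bar L_1)=\frac{|O(\bar L_1)|}{|O^-_{2g}(\F_p)|}.$$
Since $|O^-_{2g}(\F_p)|=2p^{g(g-1)}(p^g+1)\prod_{i=1}^{g-1}(p^{2i}-1)$, we get
$$-\frac{\alpha_I'(L,T)}{\nu(L)}=\frac{2(-1)^{g-1}}{p^{g(g-1)}(p^g+1)}=-(-p^g)^t\,c_g .$$
For $l=t-1$, the polynomial $\beta_k$ acquires the factor $1-p^g\tau$, and the number of embeddings is divided by $|O_{2g+1}(\F_p)|/|O_{2g}^-(\F_p)|=p^g(p^g-1)$. So $\alpha'_I$ is divided by $-p^g$. In both cases the right side of (0.1) is $0$. All these values agree with Proposition 3.3.
\end{proof}

\head{\S5. A second integral model}
Let $P$ be $L_1$ with the form negated, and let $U=P\otimes\Q_p$. Glueing along the discriminant groups gives a self-dual lattice $L^\sharp\supset L\perp P$ of rank $m+h$. Let $\M^\sharp$ be the height zero part of its Rapoport--Zink space \cite{HP}. It is formally smooth of total dimension $n+h$, its reduced scheme has dimension at most $\frac12(m+h)-1$, and its special quasi-endomorphisms form $\V^\sharp=\V\perp U$. Its generic fibre is described as in (M2), except that only one of the two $\Spin$-orbits of self-dual lattices occurs. We write $Z^\sharp$ for its special cycles, and we use two results of Li and Zhang.

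\smallskip
(LZ1) (\cite[Theorem 1.2.1]{LZ}) Each $Z^\sharp(y)$, $y\ne0$, is a Cartier divisor. If $y_1,\dots,y_{n+h}$ have nonsingular matrix $S$, then $\bigcap Z^\sharp(y_i)$ is a proper scheme, and the intersection number of the $Z^\sharp(y_i)$ is $-\alpha'(L^\sharp,S)/\nu(L^\sharp)$.

(LZ2) (Local modularity, \cite[\S7]{LZ}) For a projective curve $C\subset\M^\sharp_\red$, the function $f_C(y)=\deg\OO(Z^\sharp(y))|_C$ extends to a Schwartz function on $\V^\sharp$, and $\hat f_C=-f_C$.

\smallskip
The generic fibre of $Z^\sharp(P)$ lies over the period domain of $\M$ and parametrizes self-dual lattices $\mathcal L^\sharp\subset\mathbf V_{\rm et}\perp U$ containing $P$. Let $\X_\eta$ be the open and closed part where $\mathcal L^\sharp\cap U=P$. Such a lattice amounts to the vertex lattice $\mathcal L=\mathcal L^\sharp\cap\mathbf V_{\rm et}$ together with an anti-isometry $\mathcal L^\vee/\mathcal L\simeq P^\vee/P$. Two anti-isometries give the same $\Spin$-orbit exactly when they differ by an element of determinant $1$. Hence $\X_\eta\to\M_\eta$ is finite \'etale of degree $d=|SO(\bar L_1)|$.

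\begin{stmt}{Lemma 5.1}
There is a normal flat formal scheme $\X$ with generic fibre $\X_\eta$ which is finite over $\N\times\M^\sharp$. The maps $\pi:\X\to\N$ and $\rho:\X\to Z^\sharp(P)$ are projective and $J$-equivariant. There is a constant $c$ with $\pi^{-1}Y(x)\subset\rho^{-1}Z^\sharp(p^cx)$ for all $x$. In particular $\bigcap Y(x_i)$ is a proper scheme for regular $\bx$.
\end{stmt}

\begin{proof}
Realize $L$ and $P$ as completions of global lattices of signatures $(m-2,2)$ and $(h,0)$. For small enough level away from $p$, let $\mathscr N$ be the blown-up integral model of the Shimura variety of $L$, and let $\mathscr M^\sharp$ be the integral model for $L^\sharp$. Let $K'\subset\mathcal G(\Z_p)$ be the subgroup acting trivially on $\bar L_1$. Let $\mathscr X$ be the normalization of $\mathscr N\times\mathscr M^\sharp$ in the Shimura variety of level $K'$. On the latter, the Kuga--Satake abelian scheme of $L^\sharp$ is isogenous to a power of that of $L$. The isogeny extends to $\mathscr X$ by normality. Both factors are proper over Siegel moduli spaces, and good reduction is invariant under isogeny. So $\mathscr X$ is proper, hence projective, over each factor.

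Put $\X=\mathscr X\times_{\mathscr N}\N$. Its generic fibre is the cover of $\M_\eta$ of level $K'$, which is $\X_\eta$. The isogeny turns the framing of $X$ into a framing of $X^\sharp$ respecting the tensors. This defines $\rho$, and the degree of the isogeny gives $c$. The map $\X\to\mathscr X\times_{\mathscr M^\sharp}\M^\sharp$ is a morphism of coverings of the completion of $\mathscr X$ along its supersingular locus. It is injective on generic fibres, hence an open and closed immersion. This gives the projectivity of $\rho$ and the finiteness.

The functions on a normal flat formal scheme are the power-bounded functions on its generic fibre \cite[Theorem 7.4.1]{dJ}. So $\X$ is determined by $\X_\eta\to(\N\times\M^\sharp)_\eta$ and inherits the action of $J$. The last assertion follows from (LZ1).
\end{proof}

If $\mathcal Y$ is projective over $\M$ or $\M^\sharp$ and $z$ is a closed point of the base, we write $\mathcal Y_z$ for the resulting projective scheme over the complete local ring at $z$.

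\begin{stmt}{Lemma 5.2}
Let $P'$ be a lattice in a nondegenerate subspace $U'\subset U$, and let $\V'$ be the complement of $U'$ in $\V^\sharp$. Let $\mathcal Y\to Z^\sharp(P')$ be projective and $\Spin(\V')$-equivariant. If an irreducible component $B$ of $\mathcal Y_z\otimes\F$ maps into $Z^\sharp(y)$ for some $y\notin U'$, then $B$ maps into $\M^\sharp_\red$.
\end{stmt}

\begin{proof}
The $x\in\V'$ such that $B$ maps into some $Z^\sharp(p^rx)$ form a subspace. It is nonzero, since it contains the projection of $y$. The stabilizer of $z$ in $\Spin(\V')(\Q_p)$ is open, and a subgroup of finite index preserves $B$. That subgroup is Zariski dense and $\dim\V'\ge3$, so the subspace is all of $\V'$. Thus $B$ maps into the special cycle of a lattice of full rank in $\V^\sharp$, which is a scheme by (LZ1).
\end{proof}

\begin{stmt}{Corollary 5.3}
Let $P'\supset P$ be an integral lattice in $U$, with orthogonal basis $w_1,\dots,w_h$. Then the equations of the $Z^\sharp(w_j)$, together with $p$, form a regular sequence. In particular $Z^\sharp(P')$ is flat of dimension $n$.
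\end{stmt}

\begin{proof}
By Lemma 5.2 and induction on $j$, the local components of $Z^\sharp(w_1,\dots,w_j)\otimes\F$ not contained in $\M^\sharp_\red$ have dimension at most $n+h-1-j$. Since $h\le n$, we also have $\dim\M^\sharp_\red\le n-1$. So $Z^\sharp(P')\otimes\F$ has codimension $h+1$ in the regular formal scheme $\M^\sharp$.
\end{proof}

On $\X$ we now have the effective Cartier divisors
$$A(x)=\pi^*Z^\res(x),\quad A'(x)=\pi^*Y(x),\quad B(x)=\rho^*Z^\sharp(x),\quad B'(x)=\sum_{\mu\in P^\vee/P}\rho^*Z^\sharp(x+\mu).$$
Let $e_I^\sharp(\bx)$ be the intersection number of the $B(x_i)$, $i\notin I$, and the $B'(x_i)$, $i\in I$.

\begin{stmt}{Proposition 5.4}
For regular $\bx$ we have $e_I^\sharp(\bx)=-d\,\alpha'_I(L,T)/\nu(L)$.
\end{stmt}

\begin{proof}
The generic fibre of $Z^\sharp(P')$ is smooth and decomposes according to the value of $\mathcal L^\sharp\cap U$. By Corollary 5.3 we get an equality of cycles $\rho_*[\X]=\sum_{P'}\omega(P')[Z^\sharp(P')]$, where $\omega$ is the M\"obius function of the set of integral lattices $P'\supset P$. By Lemma 3.1 and (LZ1),
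\begin{equation}
e_I^\sharp(\bx)=-\nu(L^\sharp)^{-1}\sum_{P'}\sum_{(\mu_i)}\omega(P')\,\alpha'\big(L^\sharp,\ P'+\textstyle\sum_i\Z_p(x_i+\mu_i)\big),\tag{5.1}
\end{equation}
where $\mu_i$ runs over $P^\vee/P$ for $i\in I$, and $\mu_i=0$ for $i\notin I$.

Consider the isometric embeddings $\iota$ of $U\perp\sum\Q_px_i$ into $L^{\sharp[r]}\otimes\Q_p$, with the measure defined by a basis of $P\perp\sum\Z_px_i$. A change of basis $\gamma$ multiplies this measure by $|\det\gamma|^{2r}$. So each density in (5.1) is, up to a power of $\tau$, the volume of the set of $\iota$ which map the lattice in question into $L^{\sharp[r]}$. There are no embeddings for $r=0$, so the power of $\tau$ does not affect the derivative.

The double sum in (5.1) is therefore the derivative of $\vol(\Sigma_r)$. Here $\Sigma_r$ is the set of $\iota$ such that $\iota(P)$ is a direct summand of $L^{\sharp[r]}$ whose orthogonal complement is $I$-adapted to $\iota(\bx)$. This complement is isometric to $L^{[r]}$. By Fubini's theorem,
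$$\vol(\Sigma_r)=b(\tau)\,\alpha_I(L,T;\tau),$$
with $b$ independent of $T$ and $I$. As $\alpha_I(L,T)=0$, we obtain $e^\sharp_I(\bx)=-b(1)\,\alpha'_I(L,T)/\nu(L^\sharp)$.

To find $b(1)$, take $r=0$ and replace $\bx$ by a minimal tuple in $V$ with $|I|=h$ and adapted lattice $L$. By (4.2), $\alpha_I(L,T)=2\nu(L)$. Again by (4.2), $\vol(\Sigma_0)/\nu(L^\sharp)$ counts the self-dual lattices which meet $V$ in $L$ and $U$ in $P$. There are $2d$ of these. Hence $b(1)/\nu(L^\sharp)=d/\nu(L)$.
\end{proof}

\head{\S6. The difference between the two models}
A \emph{basic divisor} is an irreducible component of $\X_\red$ of dimension $n-1$. Put $D(x)=A(x)-B(x)$ and $D'(x)=A'(x)-B'(x)$.

\begin{stmt}{Lemma 6.1}
$D(x)$ and $D'(x)$ are locally finite linear combinations of basic divisors.
\end{stmt}

\begin{proof}
A section $x$ of $\mathbf V_{\rm et}$ lies in $\mathcal L$ if and only if it lies in $\mathcal L^\sharp$. It lies in $\mathcal L^\vee$ if and only if $x+\mu\in\mathcal L^\sharp$ for some $\mu\in P^\vee/P$, which is then unique. By (M2), $D(x)$ and $D'(x)$ vanish on the generic fibre. All four divisors are supported in $\rho^{-1}Z^\sharp(p^cx)$ for large $c$. By Lemma 5.2 their vertical components are basic.
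\end{proof}

Call a pair $(f,f')$ of maps from $\V\setminus\{0\}$ to a finite-dimensional complex vector space \emph{modular} if $f$ extends to a Schwartz function and $f'=\FF f$. This can be tested on any separating family of linear forms.

\begin{stmt}{Lemma 6.2}
For a projective curve $C\subset\X_\red$, the pair $(\deg B(x)|_C,\ \deg B'(x)|_C)$ is modular.
\end{stmt}

\begin{proof}
By the projection formula we may replace $C$ by a curve in $Z^\sharp(P)$. If $Z^\sharp(y)$ meets $C$, then $(y,P)\subset\Z_p$. So $f_C$ is supported in $\V\times P^\vee$, and by (LZ2) it is invariant under $P$. Write $f_C=\sum_\mu f_\mu\otimes1_{\mu+P}$. Our pair is $(f_0,\sum f_\mu)$, and both members are even. Restricting $\hat f_C=-f_C$ to $\V$ gives $p^{-h/2}\sum\hat f_\mu=-f_0$. Fourier inversion yields $\sum f_\mu=\FF f_0$.
\end{proof}

\begin{stmt}{Proposition 6.3}
For every basic divisor $F$, the multiplicities of $F$ in $D(x)$ and $D'(x)$ form a modular pair.
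\end{stmt}

\begin{proof}
Assume first that $a,h\ge3$. Let $z\in\M(\F)$. The line $\ell$ of \S1 defines a generically finite projective morphism
$$\varphi:\X_z\to\PP(\bL^\vee)_z$$
from the normal excellent scheme $\X_z$. By (M3), $\dim\M_\red\le n-2$. The image of $E_\Lambda$ in $\PP(\bL^\vee)$ has dimension $a-1\le n-2$. Hence $\varphi$ contracts every basic divisor.

Let $\mathcal D_z$ be the complexification of the finitely generated group of Cartier divisors on $\X_z$ supported on basic divisors. The negativity lemma \cite[\S2]{BMP} says that, for a projective birational morphism of normal excellent schemes, an exceptional Cartier divisor of degree $0$ on all contracted curves is zero. We apply it to the Stein factorization of $\varphi$. It shows that the degrees on the curves $C$ in the closed fibre which are contracted by $\varphi$ separate the elements of $\mathcal D_z$.

Under $\pi$, such a curve maps to a point or into a fibre $\{[u]\}\times\PP^{h-1}$ of some $E_\Lambda$. By Proposition 2.1 and Corollary 2.2, $A(x)$ and $A'(x)$ have degree $0$ on it. Thus
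$$\deg D(x)|_C=-\deg B(x)|_C,\qquad\deg D'(x)|_C=-\deg B'(x)|_C .$$
By Lemma 6.2, the pair $(D,D')$ with values in $\mathcal D_z$ is modular. Taking $z$ in the image of $F$ proves the assertion in this case.

In general, choose a vertex lattice $L'$, of type $h'$ say, such that $L^\diamond=L\perp L'$ has $a^\diamond,h^\diamond\ge3$. Then $L^{\diamond\sharp}=L^\sharp\perp L'^\sharp$. The chart of Lemma 1.1 for $L$ is a linear section of that for $L^\diamond$. So $\M\to\M^\diamond$ lifts to $\N\to\N^\diamond$, and $E_{\Lambda\perp L'}$ pulls back to $E_\Lambda$. Together with $\M^\sharp\to\M^{\diamond\sharp}$ and normality, this gives a morphism $j:\X\to\X^\diamond$.

Let $x\in\V\setminus\{0\}$ and $y\in L'\otimes\Q_p$. The image of a point $z$ has lattice $M_z\perp L'_W$, and the elements of $L'$ and $L'^\vee\Pi$ are endomorphisms of $X\otimes_HH^\diamond$. The analogous statements hold for $L'^\sharp$ on $\M^\sharp$. Therefore
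$$j^*D^\diamond(x+y)=1_{L'}(y)\,D(x),\qquad j^*D'^\diamond(x+y)=1_{L'^\vee}(y)\,D'(x).$$
The multiplicity of $F$ in a pull-back is a linear form on $\mathcal D_{z^\diamond}$, for $z^\diamond$ in the image of $F$. The assertion now follows from the case of $L^\diamond$, since $h^\diamond=h+h'$ and $\hat1_{L'}=p^{-h'/2}1_{L'^\vee}$.
\end{proof}

For a Schwartz function $\phi$ on $\V^n$ and regular $\bx$, put $O(\phi,\bx)=\int_J\phi(\gamma\bx)\,d\gamma$. This is a locally constant function of $\bx$.

\begin{stmt}{Corollary 6.4}
Let $\Delta_I(\bx)$ be the difference of the two sides of (0.1). There is a Schwartz function $\phi$ on $\V^n$ with $\Delta_I(\bx)=O(\FF_I\phi,\bx)$ for all $I$ and all regular $\bx$.
\end{stmt}

\begin{proof}
Let $F$ be a basic divisor, and let $N^1(F)$ be the finite-dimensional space of numerical classes of line bundles on $F$. By Lemma 6.2 the classes of $B(x)$ and $B'(x)$ in $N^1(F)$ form a modular pair. The classes of $D(x)$ and $D'(x)$ depend linearly on their multiplicities along the finitely many basic divisors meeting $F$. By Proposition 6.3 they form a modular pair, and so do the classes of $A(x)$ and $A'(x)$.

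By the projection formula and (3.1),
$$d\,e_I(\bx)-e_I^\sharp(\bx)=\sum_F\phi_{F,I}(\bx),$$
where $\phi_{F,I}$ is a multilinear expression in these classes and in the multiplicities of $F$. Hence $\phi_F=\phi_{F,\emptyset}$ is a Schwartz function, and $\phi_{F,I}=\FF_I\phi_F$. We have $\phi_{\gamma F}(\gamma\bx)=\phi_F(\bx)$ for $\gamma\in J$. By (M3) the basic divisors form finitely many $J$-orbits, with compact open stabilizers $J_F$. The sum is therefore $O(\FF_I\phi',\bx)$, where $\phi'=\sum\vol(J_F)^{-1}\phi_F$ is taken over representatives of the orbits.

By (0.2), the sum over $g$ in (0.1) is $\sum_g\sum_\Lambda c_g\,\FF_I1_{\Lambda^n}(\bx)$, with $\Lambda$ of type $h-2g$. It has the same form, because vertex lattices also form finitely many $J$-orbits. Now use Proposition 5.4.
\end{proof}

\head{\S7. An uncertainty principle}
Call $\bx$ \emph{$I$-integral} if $(x_i,x_j)\in p^{-1}\Z_p$ for all $i,j$, and $(x_i,x_j)\in\Z_p$ unless both $i$ and $j$ lie in $I$.

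\begin{stmt}{Proposition 7.1}
Let $\phi$ be a Schwartz function on $\V^n$, and put $\Phi_I=O(\FF_I\phi,\cdot)$. Suppose that, for every $I$, the function $\Phi_I$ vanishes on all $I$-minimal tuples and on all regular tuples which are not $I$-integral. Then $\Phi_I=0$ for every $I$.
\end{stmt}

\begin{proof}
We first check that the Fourier relations survive integration over $J$. Fix all variables but the $i$-th, and suppose that they form a regular $(n-1)$-tuple. Its stabilizer in $J$ is a torus $J'$ of dimension $1$, and the integration takes place over a set which is compact modulo $J'$. If $J'$ is split and $\Omega,\Omega'\subset\V$ are compact, then $\vol(\Omega\cap s\Omega')$ decreases exponentially as $s$ tends to infinity in $J'$. So in all cases the orbital integral converges absolutely after integration over any compact set of the $i$-th variable. By Fubini's theorem, $\Phi_{I\setminus\{i\}}$ and $\Phi_{I\cup\{i\}}$ are locally integrable in that variable, and $\FF$ takes the first to the second as distributions.

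We prove by descending induction on $r$ the statement

\smallskip
$(C_r)$\quad for every $I$, $\Phi_I(\bx)=0$ whenever $x_1,\dots,x_r$ are minimal and pairwise orthogonal.

\smallskip\noindent
The statement $(C_n)$ is a hypothesis, and $(C_0)$ is the assertion. Assume $(C_{r+1})$, and let $x_1,\dots,x_r$ be as in $(C_r)$. By local constancy we may move $x_{r+2},\dots,x_n$ slightly, so that the entries other than $x_{r+1}$ form a regular tuple. Let $f$ and $f'=\FF f$ be the two functions of $x_{r+1}$ considered above.

Write $\V=\V_1\perp\V_2$, where $\V_1$ is spanned by $x_1,\dots,x_r$. Let $\Lambda_1\subset\V_1$ be the vertex lattice whose dual has basis $x_1,\dots,x_r$. By the integrality hypothesis, $f$ is supported in $\Lambda_1\times\V_2$ and $f'$ in $\Lambda_1^\vee\times\V_2$. The second condition makes $f$ invariant under $\Lambda_1$. Hence $f=1_{\Lambda_1}\otimes f_2$, and $f'$ is a nonzero multiple of $1_{\Lambda_1^\vee}\otimes\hat f_2$.

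By integrality, $f_2$ is supported where $\ord q\ge0$, and $\hat f_2$ where $\ord q\ge-1$. By $(C_{r+1})$ these bounds improve to $\ord q\ge1$ and $\ord q\ge0$. In the Weil representation attached to $\V_2$, the upper unipotent matrix with entry $s$ acts by multiplication by $\psi(sq/2)$. So the distribution $f_2$ is fixed by the upper unipotent matrices with entry in $p^{-1}\Z_p$ and by the lower ones with entry in $\Z_p$. These generate $SL_2(\Q_p)$. Thus the whole metaplectic group fixes $f_2$ up to sign. Taking squares, we find $\psi(sq)f_2=f_2$ for all $s\in\Q_p$. So $f_2$ is supported on the null cone, which has measure zero. Since $f_2$ is locally integrable, $f$ and $f'$ vanish as distributions. By local constancy they vanish at all regular tuples. This proves $(C_r)$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
A tuple which is not $I$-integral has no $I$-adapted vertex lattice, over $\Z_p$ or over $W$. For such a tuple, $e_I$ vanishes by (M3), and $\alpha_I(L,T;\tau)$ and the $N_{t,I}$ vanish by definition. Hence $\Delta_I$ vanishes there. It vanishes on $I$-minimal tuples by Proposition 4.1. By Corollary 6.4 and Proposition 7.1, $\Delta_I=0$. This is (0.1), and Proposition 3.2 completes the proof.
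\end{proof}

\end{document}
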